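\documentclass[a4paper]{article}
\usepackage{a4,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Np}{N^{1,p}}
\newcommand{\Npz}{N^{1,p}_0}
\newcommand{\bdP}{\partial_{\rm P}\Om}
\newcommand{\bdSP}{\partial_{\rm SP}\Om}
\newcommand{\bdRSP}{\partial_{\rm RSP}\Om}
\newcommand{\OmM}{\overline{\Om}{}^M}
\newcommand{\CapP}{\overline{C}{}^P_p}
\newcommand{\uP}{\overline{P}}
\newcommand{\lP}{\underline{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Sc}{\mathcal{S}}
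\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator*{\essliminf}{ess\,lim\,inf}

\begin{document}

\title{Invariance of Perron solutions on the prime end boundary,
resolutivity of Borel data, and the Kellogg property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small
{\bf Abstract}. We study the Perron method for $p$-harmonic functions on the
prime end boundary of a bounded domain in a complete doubling metric measure
space supporting a $p$-Poincar\'e inequality. We show that an arbitrary
boundary function can be changed on a set of prime end capacity zero without
changing its upper and lower Perron solutions. Bounded semicontinuous functions
and characteristic functions of Borel sets are shown to be resolutive. These
results hold for the topological boundary as well. In the opposite direction,
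for every $p\ne2$ and $n\ge2$ we construct a Borel function with three values
on the boundary of the unit cube in $\R^n$ which is not resolutive. We conclude
by proving the Kellogg property for all bounded continuous data on the prime
end boundary.}

\bigskip
\noindent{\small \emph{Key words and phrases}: Borel determinacy, capacity,
Dirichlet problem, Kellogg property, Mazurkiewicz distance, metric measure
spaces, $p$-harmonic functions, Perron method, prime end boundary, resolutivity.}

\medskip
\noindent{\small Mathematics Subject Classification (2020): Primary: 31E05;
Secondary: 31C45, 35J92, 30L99, 03E60.}

\section{Introduction}

The Dirichlet problem for the $p$-Laplace equation
\[
 \operatorname{div}(|\nabla u|^{p-2}\nabla u)=0,\qquad 1<p<\infty,
\]
asks for a solution in a bounded domain $\Om$ with prescribed boundary values
$f$. The Perron method assigns to every $f$ an upper solution $\uP f$ and a
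lower solution $\lP f$, and $f$ is called resolutive if they agree. For $p=2$,
Brelot's theorem identifies the resolutive functions by means of harmonic
measure. In particular, bounded Borel functions are resolutive and sets of
capacity zero play no role. For $p\ne2$ there is no representing measure, and
much less is known.

In domains such as the slit disc or a comb, one wants to prescribe different
values for different ways of approaching a boundary point. The prime end
boundary $\bdP$, introduced for domains in metric spaces in~\cite{abbs}, makes
this possible. The Perron method for it was developed in~\cite{bbs1} for domains
finitely connected at the boundary, and by Estep and Shanmugalingam~\cite{ES}
for more general domains, where $\bdP$ need not be compact. Adamowicz and
Shanmugalingam~\cite{AS} showed that the set $\bdRSP$ of rectifiably accessible
prime ends has a complement of prime end capacity zero. They deduced that $f$
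is resolutive if it is Lipschitz on $\bdRSP$ in the Mazurkiewicz metric
\cite[Theorem~4.1]{AS}, and proved the Kellogg property for those continuous
functions that are resolutive. The resolutivity of continuous functions was
left open. Moreover, the results on Perron solutions in~\cite{AS,ES} assume that
every family of ends totally ordered by division has a lower bound.

Two basic questions have remained open even for the topological boundary of a
Euclidean domain. The first is the \emph{invariance problem}: do sets of
capacity zero influence Perron solutions? They are known not to do so for
certain characteristic functions~\cite{Kurki}, for continuous data and
quasicontinuous Sobolev data \cite{BBS2,bbs1,BBM}, and for Sobolev-resolutive
data; see Bj\"orn, Bj\"orn and Sj\"odin~\cite{BBSj} for the last result and for
a discussion of the problem. The second question is whether all bounded Borel
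functions are resolutive, see \cite[Chapter~9]{HKM} and \cite[Section~2]{Kim}.
Bounded semicontinuous functions are known to be resolutive when the domain is
regular \cite[Proposition~9.31]{HKM}.

In this paper we answer both questions. We make no assumption on the ends of
$\Om$, and we prove the following.
\begin{enumerate}
\item[(a)] Any two functions on $\bdP$ that agree outside a set of capacity zero
have the same upper and the same lower Perron solutions (Theorem~\ref{thm:inv}).
\item[(b)] A function that is lower semicontinuous and bounded from below on
$\bdRSP$ is resolutive (Theorem~\ref{thm:semi}). In particular, so is every
bounded continuous function on $\bdP$.
\item[(c)] The characteristic function of every Borel set is resolutive
(Theorem~\ref{thm:Borel}).
\item[(d)] If $p\ne2$ and $n\ge2$, there are disjoint relatively open subsets
$A,B$ of the boundary of the cube $(0,1)^n$ such that $\chi_A-\chi_B$ is not
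resolutive (Theorem~\ref{thm:counter}).
\item[(e)] The Kellogg property holds for all bounded continuous functions on
$\bdP$ (Theorem~\ref{thm:Kellogg}).
\end{enumerate}
Statements (a)--(c) also hold for the topological boundary. Thus a real-valued
Borel function with two values is always resolutive, while one with three
values need not be.

The main tool is an energy estimate for a subsolution and a supersolution on
the set where the first exceeds the second (Lemma~\ref{lem:Cacc}). It shows that
the property ``$u\le v$ on a given part of the boundary'' survives locally
uniform limits, even if the boundary values do not converge. We combine this
with several ideas from elsewhere. Lemma~\ref{lem:tight} refines a construction
in~\cite{AS}, and the use of obstacle problems in Lemma~\ref{lem:lift} goes back
to~\cite{BBS2}. The proof of~(c) uses Martin's theorem on Borel
determinacy~\cite{Martin}, and is inspired by its application to the regularity
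of values of stochastic games in \cite{Martin2,AFPS}. A different game was
related to Perron solutions by Peres and Sheffield~\cite{PS}. The example
in~(d) starts from the periodic $p$-harmonic function of Wolff~\cite{Wolff} and
Lewis~\cite{Lewis}. It superposes periodic patterns on widely separated scales,
as in~\cite{Wolff} and in the work of Llorente, Manfredi and Wu~\cite{LMW} on
$p$-harmonic measure.

The paper is organized as follows. Section~2 collects the definitions and the
known facts we need. In Section~3 we prove the energy estimate and the
invariance theorem. Section~4 contains the two resolutivity theorems, Section~5
the examples, and Section~6 the Kellogg property.

\section{Notation and preliminaries}

Throughout, $1<p<\infty$ and $(X,d,\mu)$ is a complete metric space with a
doubling measure supporting a $p$-Poincar\'e inequality. Such a space is proper
and quasiconvex. We fix a bounded domain $\Om\subset X$ with
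$C_p(X\setminus\Om)>0$, where $C_p$ is the Sobolev capacity.

\subsection{Newton--Sobolev spaces}

We refer to~\cite{BB} for the Newtonian space $\Np$ and the minimal $p$-weak
upper gradient $g_u$. For open $V\subset\Om$, the space $\Npz(V)$ consists of
the functions whose zero extensions belong to $\Np(X)$. We write $\|\cdot\|$ for
the norm of $\Np(\Om)$ and $\|\cdot\|_q$ for that of $L^q(\Om)$. The following
facts are from \cite[Chapters~1, 2, 5 and~6]{BB}.
\begin{enumerate}
\item[(N1)] We have $g_u=g_v$ a.e.\ on $\{u=v\}$. If $u_i\in\Np(V)$ are bounded
and $\Theta$ is $C^1$, then
$g_{\Theta(u_1,u_2,u_3)}\le\sum_i|\partial_i\Theta|\,g_{u_i}$ a.e. (The latter
follows by differentiating along $p$-almost every curve.)
\item[(N2)] Lipschitz functions with compact support in $V$ are dense in
$\Npz(V)$. A nonnegative function in $\Np(V)$ with a majorant in $\Npz(V)$
belongs to $\Npz(V)$.
\item[(N3)] For $z\in\Npz(\Om)$ we have $\|z\|\le C\|g_z\|_p$. The pointwise
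limit of a bounded sequence in $\Npz(\Om)$ belongs to $\Npz(\Om)$.
\item[(N4)] $C_p$ is countably subadditive and outer regular.
\end{enumerate}

\subsection{Prime ends in metric spaces}

The Mazurkiewicz distance $d_M(x,y)$ is the infimum of the diameters of the
continua in $\Om$ containing $x$ and $y$. It is bounded, and it lies between
$d$ and the inner length metric of $\Om$. In particular, $d_M$-Lipschitz
functions belong to $\Np(\Om)$.

Following~\cite{ES}, a \emph{chain} is a decreasing sequence of connected sets
$E_k\subsetneq\Om$ whose closures meet $\partial\Om$, such that
\begin{equation}\label{eq:chain}
 \dist_M(\Om\cap\partial E_k,\Om\cap\partial E_{k+1})>0
\end{equation}
and the \emph{impression} $\bigcap_k\overline{E}_k$ lies in $\partial\Om$. Note
that $E_{k+1}\subset\interior E_k$. One chain divides another if each set of the
second contains a set of the first. Classes of mutually dividing chains are
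\emph{ends}, and the minimal ends are \emph{prime ends}. A sequence in $\Om$
tends to the prime end $\xi=[E_k]$ if it eventually lies in each $E_k$. Thus
$\liminf_{y\to\xi}u(y)=\lim_k\inf_{E_k}u$.

The set of prime ends is denoted by $\bdP$, and the set of those with a
one-point impression by $\bdSP$. We use two facts from~\cite{abbs}, see also
\cite[Section~2]{ES} and \cite[Remark~2.7]{AS}. First, $\Om\cup\bdSP$ with the
prime end topology is homeomorphic to the completion $\OmM$ of $(\Om,d_M)$, by a
map fixing $\Om$. We identify these spaces. Second, if a curve in $\Om$ tends to
a point of $\partial\Om$ and has a tail in each set $E_k$ of a prime end, then
that prime end belongs to $\bdSP$. If the curve can be chosen rectifiable, the
prime end is \emph{rectifiably accessible}. Such prime ends form the set
$\bdRSP$.

\subsection{Perron solutions and the prime end capacity}

We call $v\in\Np(V)$ a superminimizer if
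$\int_V g_v^p\,d\mu\le\int_Vg_{v+\phi}^p\,d\mu$ for all $0\le\phi\in\Npz(V)$.
For $\varphi\in\Np(V)$, let $H_V\varphi$ be the $p$-harmonic function with
$H_V\varphi-\varphi\in\Npz(V)$, and put $H=H_\Om$. The following facts, and the
definition of $p$-superharmonic functions, are in \cite[Chapters~7--9]{BB}.
\begin{enumerate}
\item[(P1)] If $(\varphi_1-\varphi_2)_+\in\Npz(V)$, then
$H_V\varphi_1\le H_V\varphi_2$.
\item[(P2)] Among the functions $w\ge\varphi$ with $w-\varphi\in\Npz(V)$ there is
one of least $p$-energy, the solution of the obstacle problem. It is a
superminimizer and has a $p$-superharmonic representative. It lies a.e.\ below
every superminimizer in $\Np(V)$ that majorizes $\varphi$.
\item[(P3)] A $p$-superharmonic function $v$ in $\Om$ is finite a.e.\ and
satisfies $v(x)=\essliminf_{y\to x}v(y)$ everywhere. Each $\min\{v,k\}$ is a
superminimizer in $\Np(V)$ for $V\Subset\Om$. An increasing limit of
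$p$-(super)harmonic functions in a domain is $p$-(super)harmonic or identically
$\infty$.
\item[(P4)] The set $\HH$ of $p$-harmonic functions $\Om\to[0,1]$ is compact
under locally uniform convergence. Hence this convergence is given on $\HH$ by
the metric $\|u-v\|_1$.
\end{enumerate}

For $f:\bdP\to[-\infty,\infty]$, let $\UU_f$ be the class of $p$-superharmonic
functions $v$ in $\Om$, bounded from below, with
$\liminf_{y\to\xi}v(y)\ge f(\xi)$ for all $\xi\in\bdP$. Put
\[
 \uP f=\inf_{v\in\UU_f}v\qquad\text{and}\qquad\lP f=-\uP(-f).
\]
As in~\cite{AS}, we call $f$ \emph{resolutive} if $\uP f=\lP f$, and then write
$Pf$ for this function. The function $\uP f$ is $p$-harmonic or identically
$\pm\infty$. Indeed, the usual proof \cite[Chapter~10]{BB} uses only that
$\UU_f$ is closed under minima and under Poisson modifications in relatively
compact sets.

The \emph{prime end capacity} $\CapP(E)$ of $E\subset\bdP$ is the infimum of
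$\|\psi\|^p$ over all $\psi\in\Np(\Om)$ with $\liminf_{y\to\xi}\psi(y)\ge1$ for
every $\xi\in E$. On $\bdP$, ``q.e.''\ refers to this capacity. A finite union
of null sets is null.

\section{Sets of prime end capacity zero do not influence Perron solutions}

We first show that $\OmM$ is compact up to a set of small capacity. This will
replace the assumption on ends made in \cite{AS,ES}. The last assertion of the
lemma is \cite[Theorem~3.3]{AS}.

\begin{lem}\label{lem:tight}
There are continuous functions $\psi_j:\Om\to[0,1]$ with $\|\psi_j\|\to0$ such
that each set $\{\psi_j<1\}$ is nonempty and has compact closure in $\OmM$.
Moreover, $\CapP(\bdP\setminus\bdRSP)=0$.
\end{lem}

\begin{proof}
Fix $x_0\in\Om$. Choose $t_k\downarrow0$ such that the sets
$U_k=\{x\in\Om:\dist(x,X\setminus\Om)<t_k\}$ have measure less than $2^{-kp}$.
Then $\rho=1+\sum_k\chi_{U_k}$ is locally bounded and belongs to $L^p(\Om)$. Let
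$D(x)=\inf_\gamma\int_\gamma\rho\,ds$, the infimum being over rectifiable curves
from $x_0$ to $x$ in $\Om$, and put $\psi_j=\min\{1,D/j\}$. By quasiconvexity
$D$ is finite and locally Lipschitz. As $\rho/j$ is an upper gradient of
$\psi_j$, we get $\|\psi_j\|\to0$.

Since $\rho>k$ on $U_k$, a point with $D(x)<j$ is within inner distance $j/k$ of
$(\Om\setminus U_k)\cup\{x_0\}$. The latter set is compact in the inner metric.
Hence $\{\psi_j<1\}$ is totally bounded in the inner metric, and so also in
$d_M$.

Suppose that points $y_i\in\{\psi_j<1\}$ tend to a prime end $[E_k]$. Passing to
a subsequence, we can join $y_i$ to $y_{i+1}$ in $\Om$ by a curve of length less
than $2^{-i}$. The concatenation is rectifiable and tends to a point of the
impression. By~\eqref{eq:chain}, a sufficiently short tail of it that meets
$E_{k+1}$ lies in $E_k$. Thus $[E_k]\in\bdRSP$. It follows that every $\psi_j$
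is admissible for the capacity of $\bdP\setminus\bdRSP$.
\end{proof}

The next lemma is the energy estimate mentioned in the introduction. Its proof
uses the classical device of bending $u$ and $v$ slightly into a strict
subsolution and a strict supersolution. No differential equation is needed.

\begin{lem}\label{lem:Cacc}
Let $V\subset\Om$ be open, $L,\eps>0$, and $u,v,\eta\in\Np(V)$ with
$0\le u,v\le L$ and $0\le\eta\le1$. Put $S=\{\eta>0\}\cap\{u>v+\eps\}$. Suppose
that, for every bounded $0\le\phi\in\Np(V)$ vanishing outside $S$ and all small
$t>0$,
\begin{equation}\label{eq:var}
 \int_Sg_u^p\,d\mu\le\int_Sg_{u-t\phi}^p\,d\mu
 \quad\text{and}\quad
 \int_Sg_v^p\,d\mu\le\int_Sg_{v+t\phi}^p\,d\mu.
\end{equation}
Then, with $C$ depending only on $p$, $L$ and $\eps$,
\[
 \int_{\{u>v+2\eps\}}\eta^p(g_u^p+g_v^p)\,d\mu\le C\int_Vg_\eta^p\,d\mu.
\]
\end{lem}

\begin{proof}
By scaling we may assume that $L=1$ and $\eps<1$. Put $\tau=\eps/4$ and
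\[
 F(s)=\frac{e^{\tau s}-1}{\tau},\qquad G(s)=\frac{1-e^{-\tau s}}{\tau},\qquad
 w=F(u)-G(v).
\]
Then $u-v\le w\le u-v+\eps/2$. Take a nondecreasing $h\in C^1(\R)$ with $h=0$ on
$(-\infty,3\eps/2]$ and $h=1$ on $[2\eps,\infty)$. Below, $h$ and $h'$ are
evaluated at $w$. Write $a=F'(u)g_u$ and $b=G'(v)g_v$.

The function $\phi=\eta^phF'(u)^{p-1}$ vanishes outside $S$. Regarding it as a
$C^1$ function of $(u,v,\eta)$, we get from (N1) that, for small $t>0$,
\[
 g_{u-t\phi}\le g_u+t\bigl(-\phi_ug_u+|\phi_v|g_v+\phi_\eta g_\eta\bigr).
\]
Insert this into~\eqref{eq:var}, divide by $t$ and let $t\to0$. Since
$F''=\tau F'$, the result is
\[
 \int_S\eta^p\Bigl[(p-1)\tau h\frac{a^p}{F'(u)}+h'a^{p-1}(a-b)\Bigr]d\mu
 \le p\int_S\eta^{p-1}ha^{p-1}g_\eta\,d\mu.
\]
In the same way, $\phi=\eta^phG'(v)^{p-1}$ and $G''=-\tau G'$ give
\[
 \int_S\eta^p\Bigl[(p-1)\tau h\frac{b^p}{G'(v)}+h'b^{p-1}(b-a)\Bigr]d\mu
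 \le p\int_S\eta^{p-1}hb^{p-1}g_\eta\,d\mu.
\]
Add these inequalities and discard the nonnegative term
$h'(a^{p-1}-b^{p-1})(a-b)$. As $F'(u)$ and $G'(v)$ lie in $[1/e,e]$, H\"older's
inequality yields
$\int_S\eta^ph(a^p+b^p)\,d\mu\le C\int_Vg_\eta^p\,d\mu$. Finally, $h=1$ on
$\{u>v+2\eps\}$.
\end{proof}

We now formalize the statement that $u\le v$ on the part of the boundary where a
cutoff function is positive.

\begin{deff}\label{def:order}
Let $\eta\in\Np(\Om)$ with $0\le\eta\le1$, and let $u,v$ be bounded functions on
$\Om$. We write $u\preceq_\eta v$ if, for every $\eps>0$, the function
$\eta(u-v-\eps)_+$ has a majorant in $\Npz(\Om)$.
\end{deff}

The relation holds if $\{\eta>0\}\cap\{u>v+\eps\}\Subset\Om$ for all $\eps>0$,
and it is preserved when $v$ is increased. It is also local:
\begin{equation}\label{eq:local}
 \text{if }\eta\le\eta_1+\dots+\eta_N\text{ and }u\preceq_{\eta_i}v
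 \text{ for all }i,\text{ then }u\preceq_\eta v.
\end{equation}

\begin{prop}\label{prop:order}
Let $\eta$ be as in Definition~\ref{def:order}.
\begin{enumerate}
\item[\rm(a)] Let $u$ be $p$-subharmonic and $v$ be $p$-superharmonic, both with
values in $[0,1]$. If $u\preceq_\eta v$, then for every $\eps>0$
\[
 \|(u-v)_+\|_1\le\eps\mu(\Om)+C_\eps\|1-\eta\|,
\]
where $C_\eps$ is independent of $u$, $v$ and $\eta$.
\item[\rm(b)] The set $\{(u,v)\in\HH\times\HH:u\preceq_\eta v\}$ is closed.
\end{enumerate}
\end{prop}

\begin{proof}
Let $u,v$ be as in (a) and put $z_\eps=\eta(u-v-\eps)_+$. We claim that
\begin{equation}\label{eq:energy}
 z_\eps\in\Npz(\Om)\quad\text{and}\quad\|z_\eps\|\le C_\eps\|g_\eta\|_p.
\end{equation}
Take a bounded majorant $z\in\Npz(\Om)$ of $z_{\eps/4}$, and Lipschitz functions
$y_k$ with compact support in $\Om$ such that $y_k\to z$ in $\Np(\Om)$ and a.e.
Put $\eta_k=(\eta-4|z-y_k|/\eps)_+$. At a point where $\eta_k>0$ and
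$u>v+\eps/2$ we have $|z-y_k|<\eps\eta/4\le z$, so $y_k>0$. Thus
$\{\eta_k>0\}\cap\{u>v+\eps/2\}\Subset\Om$. By (P3), Lemma~\ref{lem:Cacc} applies
to $\eta_k$ and $\eps/2$ in some $V\Subset\Om$ containing the closure of this
set. Since $g_{\eta_k}\le g_\eta+4g_{z-y_k}/\eps$, Fatou's lemma gives
\[
 \int_{\{u>v+\eps\}}\eta^p(g_u^p+g_v^p)\,d\mu\le C_\eps\|g_\eta\|_p^p.
\]
Now $g_{z_\eps}\le g_\eta+\eta(g_u+g_v)\chi_{\{u>v+\eps\}}$, so
$z_\eps\in\Np(\Om)$. As $0\le z_\eps\le z$, the claim follows from (N2) and (N3).

Part (a) follows from~\eqref{eq:energy} because
$(u-v)_+\le\eps+z_\eps+(1-\eta)$. For (b), let $(u_k,v_k)\to(u,v)$ in
$\HH\times\HH$ with $u_k\preceq_\eta v_k$. By~\eqref{eq:energy} the functions
$\eta(u_k-v_k-\eps)_+$ are bounded in $\Npz(\Om)$. By (N3) their pointwise limit
belongs to $\Npz(\Om)$.
\end{proof}

\begin{cor}\label{cor:comp}
For every $f:\bdP\to[-\infty,\infty]$ we have $\lP f\le\uP f$.
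\end{cor}

\begin{proof}
Let $-u\in\UU_{-f}$ and $v\in\UU_f$. We must show that $u\le v$, and may assume
that $\inf v<\sup u$. Replace $u$ by $\max\{u,\inf v\}$ and $v$ by
$\min\{v,\sup u\}$, and rescale. Then $u$ and $v$ take values in $[0,1]$ and
$\limsup_{y\to\xi}(u-v)\le0$ at every prime end. A sequence in $\{\psi_j<1\}$
that leaves every compact subset of $\Om$ has a subsequence tending to a point
of $\bdSP$, by Lemma~\ref{lem:tight}. Hence
$\{\psi_j<1\}\cap\{u>v+\eps\}\Subset\Om$ for all $\eps>0$, and so
$u\preceq_{1-\psi_j}v$. Letting $j\to\infty$ and then $\eps\to0$ in
Proposition~\ref{prop:order}(a) gives $u\le v$ a.e. To get the inequality at a
given point, apply this to Poisson modifications of $u$ and $v$ near that point.
They are continuous there, and lie above $u$ and below $v$, respectively.
\end{proof}

A $p$-superharmonic function can be raised on a set of small capacity at a small
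cost. The point of the next lemma is that the function need not be bounded or
have finite energy.

\begin{lem}\label{lem:lift}
Let $v$ be $p$-superharmonic and bounded from below in $\Om$, and let
$M,\delta>0$. There is $\kappa>0$ with the following property. If
$0\le\psi\le M$ and $\|\psi\|<\kappa$, then there is a $p$-superharmonic function
$R\ge v$ such that $R\ge v+\psi$ a.e.\ and $\|R-v\|_1<\delta$.
\end{lem}

\begin{proof}
We may assume that $v\ge0$ and $M=1$. Exhaust $\Om$ by increasing open sets
$\Om_k\Subset\Om$ and put $v_k=\min\{v,k\}$. Let $u_k$ be the $p$-superharmonic
solution of the obstacle problem for $v_k+\psi$ in $\Om_k$. By (P2) and (P3),
$u_k\le v_k+1$ and $u_k\le u_{k+1}$ in $\Om_k$. Hence $R=\lim_ku_k$ is
$p$-superharmonic in $\Om$ and $v+\psi\le R\le v+1$ a.e. By (P3), $R\ge v$
everywhere.

Let $0<\eps<1$. We apply Lemma~\ref{lem:Cacc} in $\Om_k$ with $L=2/\eps$ to
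\[
 \tilde u=\min\{u_k,L\},\qquad\tilde v=\min\{(1+\eps)v_k,L\},\qquad
 \eta=(1-2\psi/\eps)_+.
\]
Where $u_k>(1+\eps)v_k+\eps$, the bound $u_k\le v_k+1$ forces $v_k<1/\eps$ and
$u_k<L$. So this set equals $\{\tilde u>\tilde v+\eps\}$, and the truncations
have no effect on it. On $S$ we also have $\psi<\eps/2$, and hence
$u_k-v_k-\psi>\eps/2$. Thus each $\phi$ as in the lemma is majorized by a
multiple of $u_k-v_k-\psi$ and belongs to $\Npz(\Om_k)$. Moreover, $u_k-t\phi$ is
a competitor in the obstacle problem for small $t$. Since $(1+\eps)v_k$ is a
superminimizer, \eqref{eq:var} holds.

The function $z=\eta(\tilde u-\tilde v-2\eps)_+$ is one such $\phi$. The lemma
and (N3) therefore give $\|z\|\le C_\eps\|\psi\|$, with $C_\eps$ independent of
$k$. We have $z\ge\eps/2$ where $u_k>(1+\eps)v+3\eps$ and $\psi<\eps/4$. By
Chebyshev's inequality, and letting $k\to\infty$,
\[
 \mu(\{R>(1+\eps)v+3\eps\})\le C'_\eps\|\psi\|^p.
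\]
Consequently,
\[
 \|R-v\|_1\le\int_\Om\min\{1,\eps v+3\eps\}\,d\mu+C_\eps'\|\psi\|^p.
\]
As $v$ is finite a.e., we can choose first $\eps$ and then $\kappa$ so that the
right-hand side is less than $\delta$.
\end{proof}

We can now prove our first main result.

\begin{thm}\label{thm:inv}
If $f,\tilde f:\bdP\to[-\infty,\infty]$ agree q.e., then $\uP f=\uP\tilde f$ and
$\lP f=\lP\tilde f$.
\end{thm}

\begin{proof}
By symmetry it suffices to prove that $\uP\tilde f\le v$ for each $v\in\UU_f$.
Let $E=\{f\ne\tilde f\}$ and $\delta>0$. Doubling and truncating admissible
functions for $E$, we find $\psi:\Om\to[0,1]$ of arbitrarily small norm such
that, for each $[E_k]\in E$, we have $\psi=1$ on $E_k$ for some $k$. Starting from
$v_0=v$, Lemma~\ref{lem:lift} gives $p$-superharmonic functions $v_j\ge v_{j-1}$
with $\|v_j-v_{j-1}\|_1<2^{-j}\delta$ and $v_j\ge v_{j-1}+\psi$ a.e., for such a
$\psi$ depending on $j$. By (P3), $v_j\ge v_{j-1}+1$ everywhere on $E_{k+1}$.

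The limit $R=\lim_jv_j$ is $p$-superharmonic, majorizes $v$, and tends to
$\infty$ at every prime end in $E$. Thus $R\in\UU_{\tilde f}$ and
$\|(\uP\tilde f-v)_+\|_1\le\delta$. Letting $\delta\to0$, we get
$\uP\tilde f\le v$ a.e. Since $\uP\tilde f$ is continuous, (P3) shows that this
holds everywhere.
\end{proof}

\section{Resolutivity of semicontinuous functions and of Borel sets}

By Lemma~\ref{lem:tight}, the next theorem applies with $E=\bdP\setminus\bdRSP$.
Taking a constant sequence $f_j$, we recover \cite[Theorem~4.1]{AS}, now without
any assumption on the ends of $\Om$.

\begin{thm}\label{thm:semi}
Let $\bdP\setminus\bdSP\subset E\subset\bdP$ with $\CapP(E)=0$. Suppose that the
restriction of $f:\bdP\to[-\infty,\infty]$ to $\bdP\setminus E$ is bounded from
below and lower semicontinuous with respect to $d_M$. Then $f$ is resolutive.
Moreover,
\[
 Pf=\lim_{j\to\infty}Hf_j
\]
for every increasing sequence of $d_M$-Lipschitz functions $f_j$ on $\OmM$ that
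converges to $f$ on $\bdP\setminus E$. The symmetric statement holds for upper
semicontinuous functions bounded from above.
\end{thm}

\begin{proof}
Such sequences exist, for example
$f_j(x)=\min\{j,\inf_{\xi\notin E}(f(\xi)+jd_M(x,\xi))\}$. Fix one, and put
$u=\lim_jHf_j$. We first show that $\uP f\le u$. We may assume that $u$ is
$p$-harmonic, since otherwise $u\equiv\infty$.

The function $z_j=Hf_j-f_j\in\Npz(\Om)$ is bounded, say by $M_j>0$. For Lipschitz
$z$ with compact support in $\Om$, the function $\psi=\min\{M_j,|z_j-z|\}$ equals
$|z_j|$ outside $\supp z$. By (N2) its norm can be made arbitrarily small. Let
$\delta>0$ and $v_0=u$. Lemma~\ref{lem:lift} gives $p$-superharmonic functions
$v_j\ge v_{j-1}$ such that $\|v_j-v_{j-1}\|_1<2^{-j}\delta$ and
\[
 v_j\ge u+|z_j|\ge f_j
\]
a.e.\ outside a compact subset of $\Om$ depending on $j$. By (P3), $v_j\ge f_j$
everywhere outside that set. So $R=\lim_jv_j$ satisfies
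$\liminf_{y\to\xi}R(y)\ge f(\xi)$ for all $\xi\notin E$. By
Theorem~\ref{thm:inv}, $\uP f\le R$. Since $\|R-u\|_1\le\delta$ and $\delta$ is
arbitrary, $\uP f\le u$.

Now apply this inequality to $-f_j$ and the constant sequence, extending $f_j$
arbitrarily to $\bdP\setminus\bdSP$. It gives $Hf_j\le\lP f_j$, and
$\lP f_j\le\lP f$ by Theorem~\ref{thm:inv}. Hence
$u\le\lP f\le\uP f\le u$, by Corollary~\ref{cor:comp}.
\end{proof}

For Borel sets we use the following form of Martin's theorem~\cite{Martin}.
Suppose that two players move alternately, with perfect information and finitely
many choices at each move. A player with no legal move loses, and the infinite
plays won by the first player form a Borel set in the product topology. Then one
of the players has a winning strategy.

\begin{thm}\label{thm:Borel}
Let $E\subset\bdP$ be such that $E\cap\bdSP$ is a Borel set. Then $\chi_E$ is
resolutive, and
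\[
 P\chi_E=\sup\{P\chi_K:K\subset E\cap\bdSP\text{ is compact}\}.
\]
\end{thm}

\begin{proof}
By Theorem~\ref{thm:inv} we may assume that $E\subset\bdSP$, so that $E$ is a
Borel subset of $\OmM$. Put $u=\uP\chi_E\in\HH$ and let $\eps>0$. We shall find a
compact $K\subset E$ with
\begin{equation}\label{eq:goal}
 \|(u-P\chi_K)_+\|_1\le4\eps.
\end{equation}
Here $\chi_K$ is resolutive by Theorem~\ref{thm:semi}. Since
$P\chi_K\le\lP\chi_E\le u$, this and (P4) prove the theorem.

\emph{Step 1: a tree of balls.} By Lemma~\ref{lem:tight} and
Proposition~\ref{prop:order}(a), we can choose $\psi=\psi_j$ so that
\begin{equation}\label{eq:root}
 \|(u'-v')_+\|_1\le\eps\quad\text{whenever }u',v'\in\HH\text{ and }
 u'\preceq_{1-\psi}v'.
\end{equation}
Let $T$ be the closure of $\{\psi<1\}$ in $\OmM$, which is compact. For a ball
$B$ in $\OmM$ with centre $\xi\in T$ and radius $r$, put
\[
 \eta_B=(1-\psi)\min\{1,(2-d_M(\cdot,\xi)/r)_+\},
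\]
and write $\preceq_B$ for $\preceq_{\eta_B}$. The root of the tree is a ball
$B_0$ with centre in $T$ and radius $r_0>\diam\OmM$, so $\eta_{B_0}=1-\psi$. The
children of a ball $B$ of radius $r$ are finitely many balls $B'$ of radius
$r/2$, centred in $T\cap2B$ and covering $T\cap2B$. Then
$\eta_B\le\sum_{B'}\eta_{B'}$. Each infinite branch $B_0,B_1,\dots$ has a limit
point $\xi\in T$, which depends continuously on the branch. Every neighbourhood
of $\xi$ contains $2B_n$ for large $n$.

\emph{Step 2: the tolerances.} For $v_1,v_2\in\HH$ define
\[
 \Delta_B(v_1,v_2)=\inf\{\|v_1-u'\|_1+\|v_2-v'\|_1:u',v'\in\HH,\ u'\preceq_Bv'\}.
\]
This function is $1$-Lipschitz in each variable. By
Proposition~\ref{prop:order}(b), it vanishes exactly when $v_1\preceq_Bv_2$.
By~\eqref{eq:local}, the maximum of $\Delta_{B'}$ over the children of $B$ is
positive wherever $\Delta_B$ is positive. Since $\HH\times\HH$ is compact and
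each generation is finite, there are numbers $\eps=\delta_0>\delta_1>\dots>0$
such that, for every $B$ of generation $n$,
\begin{equation}\label{eq:child}
 \Delta_B(v_1,v_2)\ge\delta_n\quad\Longrightarrow\quad
 \Delta_{B'}(v_1,v_2)\ge3\delta_{n+1}\text{ for some child }B'\text{ of }B.
\end{equation}
Let $\NN_n$ be a finite $\delta_{n+1}$-net in $\HH$.

\emph{Step 3: the game.} Player~I opens with $u_0\in\NN_0$ satisfying
$\|(u-u_0)_+\|_1\le2\eps$. When $B_n$ and $u_n$ are given, the play continues as
follows.
\begin{itemize}
\item Player~II chooses a child $B_{n+1}$ of $B_n$ for which there is no
$u'\in\HH$ with $\|u'-u_n\|_1\le\delta_{n+1}$ and $u'\preceq_{B_{n+1}}0$.
\item Player~I chooses $u_{n+1}\in\NN_{n+1}$ with
$\|u_{n+1}-u_n\|_1\le2\delta_{n+1}$.
\end{itemize}
Player~I always has a legal move. He wins if II has no legal move, or if the
play is infinite and the limit point of the branch lies in $E$. By Martin's
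theorem, one of the players has a winning strategy. The infinite plays that
follow a given strategy form a compact set, and hence so do their limit points.

For compact $K\subset\OmM$, let $\varphi_j^K=\min\{1,(j\dist_M(\cdot,K)-1)_+\}$,
with $\varphi_j^\emptyset=1$. These Lipschitz functions vanish near $K$ and
increase to the characteristic function of $\OmM\setminus K$.

\emph{Step 4: Player~II has no winning strategy.} Suppose that she has one, and
let $K'\subset T\setminus E$ be its compact set of limit points. By
Theorem~\ref{thm:semi}, $H\varphi_j^{K'}$ increases to
$P\chi_{\bdSP\setminus K'}\ge u$. So for some $\varphi=\varphi_j^{K'}$ the
function $u^*=H\varphi$ satisfies $\|(u-u^*)_+\|_1\le\eps$. Let I always choose
$u_n\in\NN_n$ with $\|u_n-u^*\|_1\le\delta_{n+1}$. These moves are legal. As II
wins, the play is infinite and its limit point lies in $K'$. For large $n$ we
thus have $\varphi=0$ on $2B_{n+1}$, whence
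\[
 \eta_{B_{n+1}}u^*\le|u^*-\varphi|\in\Npz(\Om).
\]
So $u^*\preceq_{B_{n+1}}0$, and the move $B_{n+1}$ was illegal. This is a
contradiction.

\emph{Step 5: conclusion.} Fix a winning strategy for I, with opening move $u_0$
and compact set of limit points $K\subset E$. Let $\varphi=1-\varphi_j^K$ and
$v=H\varphi$. We claim that $\Delta_{B_0}(u_0,v)<\delta_0$.

If not, then II can maintain the inequality $\Delta_{B_n}(u_n,v)\ge\delta_n$
forever. Indeed, by~\eqref{eq:child} she can choose $B_{n+1}$ with
$\Delta_{B_{n+1}}(u_n,v)\ge3\delta_{n+1}$. This move is legal, because
$u'\preceq_{B_{n+1}}0$ implies $u'\preceq_{B_{n+1}}v$. After any reply we have
$\Delta_{B_{n+1}}(u_{n+1},v)\ge\delta_{n+1}$. If I follows his strategy, the limit
point of this play lies in $K$, so $\varphi=1$ on $2B_n$ for large $n$. But then
\[
 \eta_{B_n}(u_n-v)_+\le|\varphi-v|\in\Npz(\Om),
\]
and so $\Delta_{B_n}(u_n,v)=0$. This contradiction proves the claim.

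The claim and~\eqref{eq:root} give $\|(u_0-v)_+\|_1\le2\eps$, and hence
$\|(u-v)_+\|_1\le4\eps$. As $j\to\infty$, the function $v$ decreases to
$P\chi_K$, by Theorem~\ref{thm:semi}. This proves~\eqref{eq:goal}.
\end{proof}

\begin{remk}\label{rem:top}
Theorems~\ref{thm:inv}, \ref{thm:semi} and~\ref{thm:Borel} also hold for the
usual Perron solutions with respect to $\partial\Om$, with the capacity $C_p$.
In the proofs, replace $\bdP$ and $\bdSP$ by $\partial\Om$, and $(\OmM,d_M)$ by
$(\overline\Om,d)$. As $\overline\Om$ is compact, one can take $\psi_j=0$ in
place of Lemma~\ref{lem:tight}. For Theorem~\ref{thm:inv}, (N4) provides
functions of small norm equal to $1$ near a given set of capacity zero.
\end{remk}

\section{Examples}

\begin{example}
In \cite[Example~5.1]{AS}, two functions on the prime end boundary of the double
comb are described whose resolutivity was left undecided. Both are bounded and
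continuous on $\bdSP$. By Theorem~\ref{thm:semi}, both are resolutive.
\end{example}

In the rest of this section $X=\R^n$ with Lebesgue measure, and we show that
Theorem~\ref{thm:Borel} does not extend to functions with three values. For a
cube, the prime end boundary is the topological boundary.

\begin{thm}\label{thm:counter}
Let $n\ge2$, $1<p<\infty$, $p\ne2$, and $Q=(0,1)^n$. There are disjoint
relatively open sets $A,B\subset\partial Q$ such that $\chi_A-\chi_B$ is not
resolutive.
\end{thm}

We use Proposition~\ref{prop:order} in the following form. Recall that all
boundary points of a cube are regular.

\begin{lem}\label{lem:cube}
Let $Q$ be an open cube and $\eta:\R^n\to[0,1]$ a Lipschitz function. Let
$u_k,v_k:Q\to[0,1]$ be $p$-harmonic, with $\limsup_{y\to\xi}(u_k-v_k)\le0$ for
all $\xi\in\partial Q\cap\supp\eta$. Suppose that, locally uniformly, $u_k$ tends
to a constant $c$ and $v_k\to v$. Then $v\ge cH_Q\eta$. In particular,
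$\liminf_{y\to\xi}v(y)\ge c$ if $\xi\in\partial Q$ and $\eta(\xi)=1$.
\end{lem}

\begin{proof}
We have $u_k\preceq_\eta v_k$, so $c\preceq_\eta v$ by
Proposition~\ref{prop:order}(b). For $w=cH_Q\eta$,
\[
 (w-v-\eps)_+\le|w-c\eta|+\eta(c-v-\eps)_+.
\]
Thus $w\preceq_1v$, and $w\le v$ by Proposition~\ref{prop:order}(a).
\end{proof}

By rescaling, the last assertion holds for any uniformly bounded sequences.

\subsection{A nonlinear mean for periodic functions}

Let $\mathcal B$ be the class of bounded $p$-harmonic functions $u(x,y)$ in the
half-plane $y>0$ with period $1$ in $x$. By the interior H\"older estimate, the
oscillation of $u(\cdot,y)$ is at most $Cy^{-\alpha}\sup|u|$ for some $\alpha>0$.
By the maximum principle in periodic strips, $u$ cannot be larger on one
horizontal line than on two lines enclosing it. These two facts show that $u$
has a limit $u(\infty)$ as $y\to\infty$, uniformly in $x$.
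Lemma~\ref{lem:cube}, applied to $u(kx,ky)$ and $v(kx,ky)$, gives
\begin{equation}\label{eq:percomp}
 u(\infty)\le v(\infty)\quad\text{if }u,v\in\mathcal B\text{ and }
 \limsup(u-v)\le0\text{ at every point of }\R.
\end{equation}
Comparing vertical translates of $u$ with constants, we see that $u(\infty)$ lies
between the minimum and the maximum of $u(\cdot,y)$ for each $y>0$. Hence
\begin{equation}\label{eq:rate}
 |u(x,y)-u(\infty)|\le Cy^{-\alpha}\sup|u|.
\end{equation}
In particular, $u(\infty)$ is continuous under bounded locally uniform
convergence in $\mathcal B$.

Let $\T=\R/\mathbb Z$. For $\varphi\in C(\T)$, let $\widehat\varphi$ be the upper
Perron solution in the half-plane with the data $\varphi$ on $\R$ and
$\min\varphi$ at infinity \cite[Chapter~9]{HKM}. It belongs to $\mathcal B$, lies
between $\min\varphi$ and $\max\varphi$, and attains the values $\varphi$
continuously on $\R$. Put
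\[
 m(\varphi)=\widehat\varphi(\infty).
\]
By~\eqref{eq:percomp}, every function in $\mathcal B$ with boundary values
$\varphi$ has this limit. So $m$ is monotone and translation invariant, and
$m(s\varphi+t)=sm(\varphi)+t$ for all $s,t\in\R$. By the strong minimum
principle, $m(\varphi)>0$ if $\varphi\ge0$ and $\varphi\not\equiv0$.

We need the following theorem of Wolff \cite[Lemma~1]{Wolff} for $p>2$ and
Lewis~\cite{Lewis} for $1<p<2$; see also~\cite{LMW}.
\begin{quote}
\emph{If $p\ne2$, there is $\Phi\in\mathcal B$, continuous up to $\R$, with
$\Phi(\infty)=0$ and $\int_0^1\Phi(x,0)\,dx\ne0$.}
\end{quote}
It follows that $m$ is not additive. Otherwise $m(\varphi)$ would equal the value
of $m$ at $N^{-1}\sum_{j=1}^N\varphi(\cdot+j/N)$, and these averages tend
uniformly to $\int_0^1\varphi\,dx$. Changing signs if necessary, we obtain
$\theta_1,\theta_2,\theta_3\in C(\T)$ with
\begin{equation}\label{eq:nonadd}
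 \theta_1+\theta_2+\theta_3=0\quad\text{and}\quad
 m(\theta_1)+m(\theta_2)+m(\theta_3)>0.
\end{equation}
This is the only place where $p\ne2$ is used.

A \emph{step function} is a function $F:\T\to\R$ that is locally constant outside
a finite set. For such $F$ put
\[
 m_*(F)=\sup\{m(\varphi):\varphi\in C(\T),\ \varphi\le F\}.
\]
The next lemma says that a rapidly repeated pattern is at least as good as the
constant given by its mean.

\begin{lem}\label{lem:hom}
Let $Z\subset\T$ be finite and nonempty, and let $I_1,\dots,I_N$ be the arcs of
$\T\setminus Z$. Let $F,\Psi_1,\dots,\Psi_N$ be step functions with
$F\le m_*(\Psi_j)$ on $I_j$. If $F_k$, $k=1,2,\dots$, are uniformly bounded step
functions with $F_k(x)=\Psi_j(kx)$ on $I_j$, then
\[
 \liminf_{k\to\infty}m_*(F_k)\ge m_*(F).
\]
\end{lem}

\begin{proof}
Let $\varphi\le F$ be continuous and $\eps>0$. Choose continuous
$\sigma_j\le\Psi_j$ with $m(\sigma_j)\ge m_*(\Psi_j)-\eps$, and let $M$ bound all
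$|\sigma_j|$ and $|F_k|$. Define $\varphi_k=-M$ on $Z$ and
\[
 \varphi_k(x)=\min\{\sigma_j(kx),-M+k\dist(x,Z)\}\quad\text{on }I_j.
\]
Then $\varphi_k$ is continuous and $\varphi_k\le F_k$. Pass to a subsequence along
which $m(\varphi_k)$ tends to its lower limit and
$\widehat{\varphi_k}\to v\in\mathcal B$ locally uniformly. This lower limit is
then $v(\infty)$. On each compact subarc of $I_j$, the functions
$\widehat{\sigma_j}(kx,ky)$ and $\widehat{\varphi_k}$ have the same boundary
values for large $k$. So Lemma~\ref{lem:cube}, applied in small squares, gives
\begin{equation}\label{eq:bv}
 \liminf_{\zeta\to x}v(\zeta)\ge\varphi(x)-\eps
\end{equation}
for $x\notin Z$.

We show that \eqref{eq:bv} also holds for $x\in Z$; compare~\cite{Bjump}. Let
$b<\varphi(x)-\eps$. The bounded $p$-subharmonic function $(b-v)_+$ tends to $0$
at all real points near $x$, except possibly $x$. Let $\omega(r)$ be its
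supremum on the half-circle of radius $r$ about $x$. Fix a $p$-harmonic function
in the upper half of $\{1/2<|\zeta|<2\}$, with continuous boundary values in
$[0,1]$ that equal $1$ on both arcs and $0$ at $\pm1$. Its maximum $\vartheta$ on
the unit half-circle is less than $1$, by the strong maximum principle.
Comparison with a rescaled copy gives
$\omega(r)\le\vartheta\max\{\omega(r/2),\omega(2r)\}$ for small $r$. Hence
$\limsup_{r\to0}\omega(r)=0$, which proves~\eqref{eq:bv} at $x$.

By~\eqref{eq:percomp}, $v(\infty)\ge m(\varphi)-\eps$. Since
$m_*(F_k)\ge m(\varphi_k)$, the lemma follows.
\end{proof}

Taking the $\Psi_j$ constant, we see that $m_*(F)$ does not change when finitely
many values of $F$ are changed.

\subsection{Construction of the non-resolutive function}

By a \emph{pattern} we mean a partition $(A,B,C)$ of $\T$ in which $A$ and $B$ are
finite unions of open arcs. Thus $C$ is compact. For $p=2$ the first two
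inequalities below force $C$ to have almost full measure, which rules out the
third.

\begin{lem}\label{lem:pattern}
Let $p\ne2$. For every $\eps>0$ there is a pattern $(A,B,C)$ with
\[
 m_*(\chi_A+\tfrac34\chi_C)\ge\tfrac34-\eps,\quad
 m_*(\chi_B+\tfrac12\chi_C)\ge\tfrac12-\eps,\quad
 m_*(\chi_A)\ge\tfrac12-\eps.
\]
\end{lem}

\begin{proof}
We apply $m$, $m_*$ and inequalities to vectors coordinatewise. Put
\[
 \mathbf a=(1,0,1),\qquad\mathbf b=(0,1,0),\qquad\mathbf c=(\tfrac34,\tfrac12,0).
\]
Let $\Sc$ be the closure of the set of all $y\in\R^3$ such that $y\le m_*(F)$ for
some step function $F:\T\to\{\mathbf a,\mathbf b,\mathbf c\}$. We may always give
$F$ the value $\mathbf c$ at its jumps, and then its three level sets form a
pattern. So we must prove that $y^*=(\tfrac34,\tfrac12,\tfrac12)\in\Sc$. Note
that $\Sc$ contains $\mathbf a$, $\mathbf b$ and $\mathbf c$, and that
$y'\le y\in\Sc$ implies $y'\in\Sc$.

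\emph{The set $\Sc$ is stable under taking means.} Let $G:\T\to\Sc$ be a step
function with the value $y^j$ on the arc $I_j$, and let $\delta>0$. Choose step
functions $\Psi_j:\T\to\{\mathbf a,\mathbf b,\mathbf c\}$ with
$m_*(\Psi_j)\ge y^j-\delta(1,1,1)$. Apply Lemma~\ref{lem:hom} to each coordinate,
with $F_k(x)=\Psi_j(kx)$ on $I_j$ and $F_k=\mathbf c$ elsewhere. Letting
$\delta\to0$ shows that $m_*(G)\in\Sc$. By uniform approximation,
\begin{equation}\label{eq:stable}
 m(\varphi)\in\Sc\quad\text{for every continuous }\varphi:\T\to\Sc.
\end{equation}

\emph{The set $\Sc$ is convex.} For $0<s<\tfrac12$ let $J_s=(-s,s)\subset\T$ and
$\lambda(s)=m_*(\chi_{J_s})$. The function $\lambda$ is nondecreasing, with values
in $(0,1)$. Fix a point $s$ where it is continuous. For $s'>s$, take a continuous
$\varphi$ with $\chi_{J_s}\le\varphi\le\chi_{J_{s'}}$. Then
$m_*(1-\chi_{J_s})\ge m(1-\varphi)\ge1-\lambda(s')$, and therefore
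$m_*(1-\chi_{J_s})\ge1-\lambda(s)$. Given $y,y'\in\Sc$, let $G=y$ on $J_s$ and
$G=y'$ elsewhere. Each coordinate of $G$ is a constant plus a nonnegative
multiple of $\chi_{J_s}$ or of $1-\chi_{J_s}$. Hence
$m_*(G)\ge\lambda(s)y+(1-\lambda(s))y'$, and the latter point belongs to $\Sc$.
As $\Sc$ is closed, it is convex.

\emph{Tangent half-spaces of $\Sc$ involve at most two coordinates.} The closed
convex set $\Sc$ has nonempty interior. By \cite[Theorem~18.8]{Rock}, it is the
intersection of its tangent half-spaces, that is, of those half-spaces
$\{x:\nu\cdot x\le\nu\cdot y\}$ that are the only supporting half-space at some
$y\in\partial\Sc$. Necessarily $\nu\ge0$. Suppose that all three coordinates of
such a $\nu$ are positive. With $\theta_i$ from~\eqref{eq:nonadd}, put
$z=(\theta_i/\nu_i-\delta)_{i=1}^3$. For small $\delta>0$ we have $\nu\cdot z<0$ on
$\T$, but $\nu\cdot m(z)>0$. As $t\downarrow0$, the open sets
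$t^{-1}(\interior\Sc-y)$ increase to $\{x:\nu\cdot x<0\}$, because the supporting
half-space is unique. One of them contains the compact set $z(\T)$. Then $y+tz$
maps $\T$ into $\Sc$, and \eqref{eq:stable} gives $y+tm(z)\in\Sc$. This
contradicts $\nu\cdot m(z)>0$.

Thus some coordinate of $\nu$ vanishes. If $\nu_1=0$, then
$\nu\cdot y^*=\nu\cdot\tfrac12(\mathbf a+\mathbf b)$. If $\nu_2=0$, then
$\nu\cdot y^*\le\nu\cdot\mathbf a$. If $\nu_3=0$, then
$\nu\cdot y^*=\nu\cdot\mathbf c$. So $y^*$ lies in every tangent half-space, and
hence in $\Sc$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
\emph{Step 1: a periodic function.} Fix $\eps_j>0$ with
$\sum_{j\ge0}2\eps_j\le0.01$, and start from the pattern
$(A_0,B_0,C_0)=(\emptyset,\emptyset,\T)$. Given $(A_j,B_j,C_j)$, take a pattern
$(A,B,C)$ from Lemma~\ref{lem:pattern} with $\eps=\eps_j$. For a large integer $k$
put
\begin{align*}
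 A_{j+1}&=A_j\cup\{x\in\interior C_j:kx\in A\},\\
 B_{j+1}&=B_j\cup\{x\in\interior C_j:kx\in B\},
\end{align*}
and let $C_{j+1}$ be the rest of $\T$. Consider the step functions
\[
 F_j=\chi_{A_j}+\tfrac34\chi_{C_j},\quad
 G_j=\chi_{A_{j+1}}+\tfrac12\chi_{C_j\setminus A_{j+1}},\quad
 L_j=\chi_{B_j}+\tfrac12\chi_{C_j}.
\]
On $A_j\cup B_j$ we have $F_{j+1}=G_j=F_j$ and $L_{j+1}=L_j$. On $\interior C_j$,
the functions $F_{j+1}$, $G_j$ and $L_{j+1}$ are the values at $kx$ of
\[
 \chi_A+\tfrac34\chi_C,\qquad\tfrac12+\tfrac12\chi_A,\qquad
 \chi_B+\tfrac12\chi_C.
\]
The means $m_*$ of these are at least $\frac34-\eps_j$, $\frac34-\eps_j$ and
$\frac12-\eps_j$. By Lemma~\ref{lem:hom}, we can therefore fix $k$ so that
\[
 \min\{m_*(F_{j+1}),m_*(G_j)\}\ge m_*(F_j)-2\eps_j,\qquad
 m_*(L_{j+1})\ge m_*(L_j)-2\eps_j.
\]
Since $F_0=\frac34$ and $L_0=\frac12$, it follows that $m_*(G_j)\ge0.74$ and
$m_*(L_j)\ge0.49$ for all $j$. Define $f=1$ on $\bigcup_jA_j$, $f=0$ on
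$\bigcup_jB_j$, and $f=\frac12$ on $C_\infty=\bigcap_jC_j$.

Let $\ell\ge f$ be lower semicontinuous. The open set $\{\ell>0.495\}$ contains
$C_\infty$. By compactness it contains some $C_j$, and then
$\ell\ge G_j-0.005$. Since also $\ell\ge0$, we conclude that
\begin{equation}\label{eq:minorant}
 \text{there is a continuous }\varphi:\T\to[0,1]\text{ with }\varphi\le\ell
 \text{ and }m(\varphi)\ge0.73.
\end{equation}
If instead $\ell\ge1-f$, the same argument with $L_j$ gives~\eqref{eq:minorant}
with $0.48$ in place of $0.73$.

\emph{Step 2: transfer to the cube.} Let $\Gamma=(0,1)^{n-1}\times\{0\}$. For
$k=1,2,\dots$ put $f_k(\xi)=f(k\xi_1)$ on $\Gamma$, and $f_k=\frac12$ on the rest
of $\partial Q$. Then $2f_k-1$ is the difference of the characteristic functions
of two disjoint relatively open sets. We show that $f_k$ is not resolutive for
large $k$.

Take Lipschitz functions $\eta,\theta:\R^n\to[0,1]$ such that $\eta=1$ at the
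centre of $\Gamma$, $\theta=1$ on $\supp\eta$, and
$\Gamma'=\partial Q\cap\supp\theta\subset\Gamma$. Fix $x_0\in Q$ with
$H_Q\eta(x_0)\ge0.9$. Choose $v_k\in\UU_{f_k}$ with
$v_k(x_0)\le\uP f_k(x_0)+1/k$. Since $\Gamma'$ is compact, the function
\[
 \ell_k(t)=\inf\Bigl\{\liminf_{y\to\xi}v_k(y):\xi\in\Gamma',\ k\xi_1=t
 \text{ in }\T\Bigr\}
\]
is lower semicontinuous on $\T$, and $\ell_k\ge f$. Let $\varphi_k\le\ell_k$ be
given by~\eqref{eq:minorant}. Let $w_k$ be the $p$-harmonic function in $Q$ with
the continuous boundary values $\theta(\xi)\varphi_k(k\xi_1)$. By comparison,
$w_k\le v_k$. The $p$-harmonic function
$u_k(x)=\widehat{\varphi_k}(kx_1,kx_n)$ has the same boundary values as $w_k$ on
$\partial Q\cap\supp\eta$. By~\eqref{eq:rate}, $u_k-m(\varphi_k)\to0$ locally
uniformly in $Q$. Applying Lemma~\ref{lem:cube} along convergent subsequences, we
obtain
\[
 \liminf_{k\to\infty}\uP f_k(x_0)\ge\liminf_{k\to\infty}w_k(x_0)\ge0.9\cdot0.73.
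\]
In the same way, $\liminf_k\uP(1-f_k)(x_0)\ge0.9\cdot0.48$. Since
$\uP(1-f_k)=1-\lP f_k$, this gives
\[
 \liminf_{k\to\infty}\bigl(\uP f_k(x_0)-\lP f_k(x_0)\bigr)
 \ge0.9\cdot1.21-1>0.\qedhere
\]
\end{proof}

\section{The Kellogg property}

The Kellogg property for the prime end boundary was proved in~\cite{Bj17} for
domains finitely connected at the boundary. In \cite[Theorem~6.5]{AS} it was
proved for resolutive continuous data, under the assumption on ends. We now
obtain it for every $\Om$ and without assuming resolutivity. As in those papers,
we localize to components of $B\cap\Om$, where $B$ is a ball. We use the
classical Kellogg property \cite[Theorem~3.9]{BBS}: for each nonempty open
$W\subset\Om$ there is $N_W\subset\partial W$ with $C_p(N_W)=0$ such that
$H_W\theta(y)\to\theta(x)$ as $y\to x$, for all Lipschitz functions $\theta$ on
$X$ and all $x\in\partial W\setminus N_W$.

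\begin{thm}\label{thm:Kellogg}
There is a set $I\subset\bdP$ with $\CapP(I)=0$ and
$\bdP\setminus I\subset\bdRSP$ such that
\[
 \lim_{y\to\xi}\uP f(y)=\lim_{y\to\xi}\lP f(y)=f(\xi)
\]
whenever $\xi\in\bdP\setminus I$, $f$ is bounded, and $f|_{\bdRSP}$ is continuous
at $\xi$.

If $f$ is bounded and $f|_{\bdRSP}$ is continuous, then $Pf$ is the only bounded
$p$-harmonic function in $\Om$ with the limit $f(\xi)$ at q.e.\ $\xi\in\bdP$.
\end{thm}

\begin{proof}
Consider the balls $B$ with rational radii and centres in a countable dense
subset of $X$. Let $N$ be the union of the sets $N_W$ over all components $W$ of
the sets $B\cap\Om$. Let $I$ consist of $\bdP\setminus\bdRSP$ and the prime ends
whose impression is a point of $N$. By (N4), there are functions of arbitrarily
small norm that equal $1$ near $N$. Together with Lemma~\ref{lem:tight}, this
shows that $\CapP(I)=0$.

Let $\xi\notin I$ have the impression $\{x\}$, and let
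$\varphi=\min\{1,Ld_M(\cdot,\xi)\}$ with $L>0$. We claim that $H\varphi(y)\to0$ as
$y\to\xi$. Take one of the above balls $B=B(z,r)$ with $d(x,z)<r/2$. The points
$y\in\Om$ with $d_M(y,\xi)<r/8$ all lie in one component $W$ of $B\cap\Om$, and
$x\in\partial W$. As $W$ is pathwise connected, $\varphi\le2Lr$ on $W$. Put
\[
 \theta=2Lr+4d(\cdot,x)/r\quad\text{and}\quad
 \kappa=\min\{1,(4-4d(\cdot,z)/r)_+\}.
\]
Then $\theta\ge1$ wherever $\kappa<1$. Hence, in $W$,
\[
 (H\varphi-\theta)_+\le\min\{|H\varphi-\varphi|,\kappa\}.
\]
The right-hand side belongs to $\Npz(B\cap\Om)$. By (N2), its restriction to the
component $W$ belongs to $\Npz(W)$. Now (P1) gives $H\varphi\le H_W\theta$ in $W$.
Since $x\notin N_W$, we get $\limsup_{y\to\xi}H\varphi(y)\le2Lr$. Letting $r\to0$
proves the claim.

Suppose that $|f|\le M$ and that $f|_{\bdRSP}$ is continuous at $\xi$. Given
$\eps>0$, we have $|f-f(\xi)|\le\eps+2M\varphi$ on $\bdRSP$ for large $L$. By
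Theorems~\ref{thm:inv} and~\ref{thm:semi},
\[
 f(\xi)-\eps-2MH\varphi\le\lP f\le\uP f\le f(\xi)+\eps+2MH\varphi.
\]
The claim now gives the first assertion.

If $f|_{\bdRSP}$ is continuous, then $f$ is resolutive by Theorem~\ref{thm:semi},
and $Pf$ has the stated limits. If $u$ is a bounded $p$-harmonic function with
these limits q.e., then Theorem~\ref{thm:inv} gives $\uP f\le u\le\lP f$. Hence
$u=Pf$.
\end{proof}

\end{document}
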